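\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\ud{\,\textnormal{d}}
\newcommand\ii{\textnormal{i}}
\newcommand\ee{\textnormal{e}}
\newcommand\px{\partial_x}
\newcommand\pt{\partial_t}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cL{\mathcal{L}}
\newcommand\cT{\mathcal{T}}
\DeclareMathOperator\sech{sech}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\Span{span}

\title[Asymptotic stability for the 1D Zakharov system]
{Asymptotic stability of all solitary waves of the 1D Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
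Every solitary wave of the one-dimensional Zakharov system, whatever its frequency and its subsonic speed, is shown to be asymptotically stable under small perturbations in the energy space.
The main step is to prove, for all values of the parameters, that the linearized operator has no nonzero imaginary eigenvalue and no threshold resonance.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the long time behavior of solutions of the Zakharov system on the line
\begin{equation}\label{Z}
\begin{cases}
\ii\pt\psi+\px^2\psi=n\psi\\
\pt n+\px v=0\\
\pt v+\px(n+|\psi|^2)=0
\end{cases}
\qquad (t,x)\in\R\times\R.
\end{equation}
The system was introduced in~\cite{Za} to couple the envelope $\psi$ of a Langmuir wave in a plasma with the fluctuation $n$ of the ion density and the ion velocity~$v$.
We write $W=(\psi,n,v)$ and work in the energy space
\[
X=H^1(\R,\C)\times L^2(\R,\R)\times L^2(\R,\R).
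\]
Any initial datum in $X$ generates a global solution $W\in\cC(\R,X)$. The solution depends continuously on the datum, locally uniformly in time, and data in $H^\infty=\bigcap_s H^s(\R)$ give solutions that are smooth with values in $H^\infty$ (see~\cite{GTV,OT,SS}). Three quantities are conserved:
\begin{align*}
\mathcal M[W]&=\int|\psi|^2\ud x \tag{Mass}\\
\mathcal P[W]&=\int\big(\Im(\bar\psi\px\psi)+nv\big)\ud x \tag{Momentum}\\
\mathcal E[W]&=\int\Big(|\px\psi|^2+n|\psi|^2+\frac12n^2+\frac12v^2\Big)\ud x. \tag{Energy}
\end{align*}
The flow commutes with the phase shifts and translations
\[
\cT_{\gamma,\sigma}W=\big(\ee^{-\ii\gamma}\psi(\cdot+\sigma),\,n(\cdot+\sigma),\,v(\cdot+\sigma)\big),\quad(\gamma,\sigma)\in\R^2.
\]
It has no scaling, Galilean or Lorentz symmetry.

\smallskip

For $\omega>0$ and $c\in(-1,1)$, let
\[
\phi_{\omega,c}(x)=\sqrt{2\omega(1-c^2)}\,\sech(\sqrt\omega x),\quad
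N_\omega(x)=-2\omega\sech^2(\sqrt\omega x),
\]
and
\[
Q_{\omega,c}=\big(\ee^{\ii cx/2}\phi_{\omega,c},\,N_\omega,\,cN_\omega\big).
\]
Then $W(t)=\cT_{-(\omega+c^2/4)t,\,-ct}\,Q_{\omega,c}$ solves~\eqref{Z}. These solitary waves are known in plasma physics as Langmuir solitons~\cite{GTWH}. For lack of symmetries, neither $\omega$ nor $c$ can be normalized.
The orbital stability of the whole family goes back to Wu~\cite{Wu} and Ohta~\cite{Oh}; see also~\cite{AB} and \S\ref{S:waves}.

\begin{proposition}[\cite{Oh,Wu}]\label{PR:1}
Let $\omega_0>0$, $c_0\in(-1,1)$ and $\varepsilon>0$. There is $\delta>0$ such that every solution $W$ of~\eqref{Z} with $\|W(0)-Q_{\omega_0,c_0}\|_X<\delta$ satisfies
\[
\sup_{t\in\R}\,\inf_{(\gamma,\sigma)\in\R^2}\|\cT_{\gamma,\sigma}W(t)-Q_{\omega_0,c_0}\|_X<\varepsilon.
\]
\end{proposition}

Our main result is that such solutions converge to a solitary wave. It holds in the same space and for the same range of parameters as Proposition~\ref{PR:1}, with no spectral assumption.

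\begin{theorem}\label{TH:1}
Let $\omega_0>0$ and $c_0\in(-1,1)$. There is $\delta>0$ such that, for every solution $W$ of~\eqref{Z} with $\|W(0)-Q_{\omega_0,c_0}\|_X<\delta$, one can find $\omega_+>0$, $c_+\in(-1,1)$ and $\cC^1$ functions $\gamma,\sigma:[0,\infty)\to\R$ for which
\begin{equation}\label{eq:AS}
\lim_{t\to+\infty}\cT_{\gamma(t),\sigma(t)}W(t)=Q_{\omega_+,c_+}
\end{equation}
weakly in $X$, and strongly in $L^\infty(I)\times L^2(I)\times L^2(I)$ for every bounded interval~$I$. Moreover, $\dot\sigma(t)\to c_+$ and $\dot\gamma(t)\to\omega_++\frac14c_+^2$ as $t\to+\infty$.
\end{theorem}

\begin{remark}
The proof also gives decay of the full local energy norm, in a time integrated sense. The remainder $(u,m,w)$ defined in~\eqref{def:u} satisfies
\[
\int_0^\infty\!\!\int_\R\ee^{-\frac15\sqrt{\omega_0}|x|}\big(|\px u|^2+|u|^2+m^2+w^2\big)\ud x\ud t\leq C\varepsilon^2,
\]
where $\varepsilon$ is the bound~\eqref{eq:small} provided by orbital stability. As for the Schr\"odinger equation in~\cite{Ma1}, we do not prove that $\px u(t)\to0$ strongly in $L^2_{\rm loc}$ as $t\to+\infty$. Since one step of the proof uses compactness, we obtain no explicit value of $\delta$.
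\end{remark}

\begin{remark}\label{RK:2}
The limit~\eqref{eq:AS} cannot hold in the norm of $X$, even along a sequence of times, unless $W$ is a solitary wave. This follows from Proposition~\ref{PR:1}, applied to $Q_{\omega_+,c_+}$ backwards in time. Consequently, a solution as in Theorem~\ref{TH:1} whose trajectory is relatively compact in $X$ modulo the maps $\cT_{\gamma,\sigma}$ is a solitary wave. In particular, there is no breather near a Langmuir soliton.
\end{remark}

To our knowledge, asymptotic stability was not known for any solitary wave of~\eqref{Z}, even for smooth and localized perturbations.
The closest earlier work is by Martel and Rialland~\cite{MR}. With this problem as their motivation, they proved that sufficiently small solitary waves have no internal mode. Theorem~\ref{TH:2} below excludes internal modes and threshold resonances for all $(\omega,c)$.
Mart\'inez~\cite{Mz} used virial estimates to prove local decay for solutions of~\eqref{Z} with $\psi$ odd, a symmetry that rules out solitary waves, and Rialland~\cite{Ri2} constructed multi-solitary waves.

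\smallskip

Small, slowly moving solutions of~\eqref{Z} are formally described by the focusing cubic Schr\"odinger equation, obtained by setting $n=-|\psi|^2$ (see~\cite{SS}). For that integrable equation, the analogue of Theorem~\ref{TH:1} is false, because a soliton can form a bound state with an arbitrarily small one~\cite{ZS}. At the linear level, the obstruction is a threshold resonance.
Martel~\cite{Ma1} showed that a defocusing quintic term restores asymptotic stability in the energy space. Other semilinear perturbations, with or without internal mode, were then treated in~\cite{CM,Ma2,Ri1}. By Theorem~\ref{TH:1}, the coupling to sound waves has the same stabilizing effect, and not only in the perturbative regime.

\smallskip

The proof starts from the idea of~\cite{Ma1}, which itself builds on~\cite{CGNT,KMM,KMMV}. A virial estimate at a large scale reduces the problem to a bounded region, and a conjugate identity turns the linearized problem into one with a sign.
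Our main observation is that the conjugate identity of the cubic equation remains true when an imaginary constant is added to the Darboux operator (Lemma~\ref{LE:conj}). At a given time frequency, the acoustic field consists of two counter-propagating waves, each with its own wave number. We apply one shifted Darboux transformation for each of them. The linearized problem then becomes a convex combination of two problems with constant coefficients (Proposition~\ref{PR:3}). Up to and including the threshold, this yields a sum of squares, and the resonance of the cubic equation disappears because the two wave numbers differ.
Above the threshold, we continue the transformed function to the complex plane and compute a monodromy. Complex analysis was used earlier to exclude embedded eigenvalues for the pure power Schr\"odinger equation by Perelman~\cite{Pe} and by Krieger and Schlag~\cite{KS}; see also~\cite{CGP} for general nonlinearities.

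\smallskip

Since our transformation depends on the time frequency, we close the virial estimate after a Fourier transform in time, instead of using a second virial estimate as in~\cite{Ma1}. Closing a virial estimate by a smoothing estimate in the sense of Kato~\cite{Ka} is a strategy due to Cuccagna and Maeda~\cite{CM}; see also~\cite{BCDM}. In the version given here, a compactness argument takes the place of the resolvent bounds.

\subsection*{Notation}
We write $\|\cdot\|$ for the $L^2(\R)$ norm and $\langle f,g\rangle=\int f\cdot\bar g\ud x$, for scalar or vector functions. An element $(u,m,w)$ of $X$ with $u=u_1+\ii u_2$ is identified with the real vector $U=(u_1,u_2,m,w)$. The letter $V=(V_1,V_2,V_3,V_4)$ is reserved for functions with values in $\C^4$, and $X_\C=H^1\times H^1\times L^2\times L^2$ is the complexification of $X$. We also use the larger space
\[
\dot X=\big\{V:\ V_1,V_2\in H^1_{\rm loc}(\R),\ \ V_1',V_2',V_3,V_4\in L^2(\R)\big\}.
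\]
For $V\in\dot X$, one has $|V_1(x)|+|V_2(x)|=O((1+|x|)^{1/2})$.
We abbreviate $\phi=\phi_{\omega,c}$ and $N=N_\omega$. In Section~\ref{S:3}, constants denoted by $C$ may depend on $(\omega_0,c_0)$, but not on $\varepsilon$, $\eta$, $A$ or $T$. Constants denoted by $K$ may also depend on $A$.

\section{Preliminaries}

\subsection{Solitary waves}\label{S:waves}
Set $L=-\px^2+\omega+N$. The explicit formulas give
\begin{equation}\label{eq:id}
L\phi=0,\quad \phi^2=-(1-c^2)N,\quad \|\phi\|^2=4(1-c^2)\omega^{\frac12},\quad\|N\|^2=\frac{16}3\omega^{\frac32}.
\end{equation}
Let us recall why Proposition~\ref{PR:1} holds. With $\varphi=\ee^{-\ii cx/2}\psi$,
\begin{multline*}
\mathcal E-c\mathcal P+\frac{c^2}4\mathcal M=\int\Big(|\px\varphi|^2-\frac{|\varphi|^4}{2(1-c^2)}\Big)\\
+\frac12\int(v-cn)^2+\frac{1-c^2}2\int\Big(n+\frac{|\varphi|^2}{1-c^2}\Big)^2.
\end{multline*}
The first integral is the energy of a cubic Schr\"odinger equation. Under the constraint $\|\varphi\|=\|\phi\|$, its minimizing sequences converge to $\phi$ in $H^1$ up to phases and translations~\cite{CL}. The other two terms then control $n$ and $v$.

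\subsection{Spectral properties}
Linearizing~\eqref{Z} around a solitary wave, in the frame of the wave, leads to $\pt V=\cL V$, where
\[
\cL V=\Big(LV_2,\ -LV_1-\phi V_3,\ (cV_3-V_4)',\ (cV_4-V_3-2\phi V_1)'\Big).
\]
We introduce the vectors
\begin{align*}
Z_1&=(\phi',0,N',cN'),& Y_1&=(\phi',0,0,0),\\
Z_2&=(0,-\phi,0,0),& Y_2&=(0,-\phi,0,0),\\
Z_3&=(\partial_\omega\phi,0,\partial_\omega N,c\,\partial_\omega N),& Y_3&=(\phi,0,0,0),\\
Z_4&=(\partial_c\phi,\tfrac12x\phi,0,N),& Y_4&=(0,-2\phi',cN,N).
\end{align*}

\begin{lemma}\label{LE:1}
Let $\omega>0$ and $c\in(-1,1)$.
\begin{enumerate}
\item[(i)] $\cL Z_1=\cL Z_2=0$, $\cL Z_3=-Z_2$ and $\cL Z_4=-Z_1$.
\item[(ii)] $\langle\cL V,Y_3\rangle=\langle\cL V,Y_4\rangle=0$ for all $V\in X_\C$.
\item[(iii)] The matrix $\Gamma=(\langle Z_l,Y_j\rangle)_{1\leq j,l\leq4}$ is block diagonal, with two invertible $2\times2$ blocks.
\item[(iv)] If $V\in\dot X$ and $\cL V=0$, then $V\in\Span(Z_1,Z_2)$.
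\end{enumerate}
\end{lemma}

\begin{proof}
From~\eqref{eq:id} we get
\begin{gather*}
L\phi'=-N'\phi=-2N\phi',\quad L(x\phi)=-2\phi',\quad L\partial_\omega\phi=-\phi-\phi\,\partial_\omega N,\\
L\partial_c\phi=0,\quad 2\phi\,\partial_\omega\phi=-(1-c^2)\partial_\omega N,\quad\phi\,\partial_c\phi=cN,
\end{gather*}
and (i) follows. Next, $\langle\cL V,Y_3\rangle=\langle V_2,L\phi\rangle=0$ and
\[
\langle\cL V,Y_4\rangle=2\int V_1\big(L\phi'+N'\phi\big)+\int V_3\big(\phi^2+(1-c^2)N\big)'=0.
\]
By parity, $\Gamma$ is block diagonal. Its first block is diagonal with entries $\|\phi'\|^2$ and $\|\phi\|^2$. By~\eqref{eq:id}, the second block is
\[
\begin{pmatrix}
(1-c^2)\omega^{-\frac12}&-4c\,\omega^{\frac12}\\
8c\,\omega^{\frac12}&2(1-c^2)\omega^{\frac12}+\frac{16}3\omega^{\frac32}
\end{pmatrix},
\]
whose determinant is positive.

Finally, let $V$ be as in (iv). The functions $cV_3-V_4$ and $cV_4-V_3-2\phi V_1$ are constant and belong to $L^2$, so they vanish. Hence $V_4=cV_3$ and $V_3=-2\phi V_1/(1-c^2)$, and the first two equations become $LV_2=0$ and $(L+2N)V_1=0$. These have the solutions $\phi$ and $\phi'$ respectively, and any independent solution grows exponentially. Thus $V\in\Span(Z_1,Z_2)$.
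\end{proof}

Because of the acoustic part, the essential spectrum of $\cL$ is the whole imaginary axis, so any imaginary eigenvalue is embedded. The Schr\"odinger part has thresholds at $\pm\ii\omega$. The next result excludes both nonzero imaginary eigenvalues and threshold resonances, since $\dot X$ allows $V_1$ and $V_2$ to have nonzero limits at infinity.

\begin{theorem}\label{TH:2}
Let $\omega>0$, $c\in(-1,1)$ and $\lambda\in\R\setminus\{0\}$. If $V\in\dot X$ satisfies $\cL V=\ii\lambda V$ in the sense of distributions, then $V=0$.
\end{theorem}

The proof is given in \S\ref{S:transformed} and \S\ref{S:absence}.

\subsection{Conjugate identity}
Let
\[
q=\sech x,\quad S=\px+\tanh x,\quad S^*=-\px+\tanh x,\quad M=1-\px^2.
\]
Then $S^*S=M-2q^2$ and $SS^*=M$. For $k\in\R$, we define the shifted operator
\[
R_k=S^*+\ii k,\quad\mbox{with formal adjoint}\quad R_k^*=S-\ii k.
\]
For any smooth function $h$,
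\begin{equation}\label{eq:Sq}
S(qh)=qh',\quad qR_kh=-(\px-\ii k)(qh).
\end{equation}

\begin{lemma}\label{LE:conj}
For all $k\in\R$ and all smooth functions $h$,
\begin{equation}\label{eq:conj}
M^2R_kh-R_kM^2h=4q\,(qh)''',\qquad R_k^*R_k=1-(\px-\ii k)^2.
\end{equation}
\end{lemma}

For $k=0$, the first identity is the cubic case of the identity of~\cite[\S3.4]{CGNT} and~\cite[Lemma~2]{Ma1}. Indeed, with $L_+=S^*S-4q^2$, it reads $SL_+(S^*)^2=S^*M^2$. What matters for us is that the commutator does not depend on $k$, and that $R_k^*R_k$ still has constant coefficients.

\begin{proof}
Since $M^2$ commutes with $\px$ and with constants, $[M^2,R_k]=[M^2,\tanh x]$. As compositions of operators, $\ee^{\mp x}M\ee^{\pm x}=-(\px^2\pm2\px)$. Therefore
\begin{align*}
\cosh x\,[M^2,\tanh x]\cosh x&=\cosh x\,M^2\sinh x-\sinh x\,M^2\cosh x\\
&=\tfrac12\big(\ee^{-x}M^2\ee^x-\ee^xM^2\ee^{-x}\big)=4\px^3,
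\end{align*}
which is the first identity. For the second one, we expand
$R_k^*R_k=SS^*+\ii k(S-S^*)+k^2=M+2\ii k\px+k^2$.
\end{proof}

\section{Asymptotic stability}\label{S:3}

\subsection{Modulation}
Let $\omega_0>0$ and $c_0\in(-1,1)$ be given. A superscript $0$, as in $\cL^0$, $Z_j^0$ or $Y_j^0$, means that $(\omega,c)=(\omega_0,c_0)$. Set
\[
\kappa=\frac{\sqrt{\omega_0}}{10},\quad\rho(x)=\sech(\kappa x),\quad A_0=\max\Big(1,\frac2\kappa\Big).
\]
For $(\omega,c)$ near $(\omega_0,c_0)$, the functions $\phi$ and $N$ and any of their derivatives in $(x,\omega,c)$, multiplied by any fixed power of $x$, are $O(\rho^4)$. For $A\geq A_0$, let
\[
\zeta_A(x)=\ee^{-|x|/A},\quad\Phi_A(x)=\int_0^x\zeta_A^2.
\]
We use two Hilbert norms, a strong one at scale $A$ and a weak one at the scale of the solitary wave:
\begin{align*}
\|V\|_A^2&=\sum_{j=1,2}\big(\|(\zeta_AV_j)'\|^2+\|\rho V_j\|^2\big)+\sum_{j=3,4}\|\zeta_AV_j\|^2,\\
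\|V\|_*^2&=\sum_{j=1,2}\|\rho V_j\|^2+\sum_{j=3,4}\|\rho V_j\|_{H^{-1}(\R)}^2.
\end{align*}
Note that $\|V\|_A\leq C\|V\|_{X_\C}$, and that $|\langle V,Y\rangle|\leq C\|V\|_*$ whenever $|Y|+|Y'|\leq C\rho^2$.

\begin{lemma}\label{LE:norms}
Let $A\geq A_0$ and $B\geq0$. For $V\in X_\C$ and $j=1,2$,
\begin{gather}
\|V\|_*\leq\|\rho V\|\leq C\|V\|_A,\quad\|\rho V_j'\|\leq C\|V\|_A,\label{eq:n1}\\
\|\rho V\|_{L^2(|x|>B)}\leq C\ee^{-\kappa B/4}\|V\|_A.\label{eq:n2}
\end{gather}
For $u\in H^1(\R,\C)$,
\begin{equation}\label{eq:n3}
\big\|\zeta_A|u|^2\big\|\leq2A\|u\|_{L^\infty}\|(\zeta_Au)'\|.
\end{equation}
\end{lemma}

\begin{proof}
We have $\rho\leq2\ee^{-\kappa|x|/2}\zeta_A$ and $|\zeta_AV_j'|\leq|(\zeta_AV_j)'|+|\zeta_AV_j|$, which give~\eqref{eq:n1}. By the Cauchy--Schwarz inequality, $|\zeta_AV_j(x)|\leq C(1+|x|)^{1/2}\|V\|_A$, and~\eqref{eq:n2} follows.

Inequality~\eqref{eq:n3} is from~\cite[Claim~1]{KMM}; we recall the argument. Let $f=\zeta_Au$. Integrating by parts on each half line, and dropping the nonpositive boundary terms at $0$,
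\[
\big\|\zeta_A|u|^2\big\|^2=\int\ee^{2|x|/A}|f|^4\leq2A\int\ee^{2|x|/A}|f|^3|f'|\leq2A\|u\|_{L^\infty}\big\|\zeta_A|u|^2\big\|\,\|f'\|.\qedhere
\]
\end{proof}

Let $\varepsilon>0$ be small, and let $W$ be a solution with $\|W(0)-Q_{\omega_0,c_0}\|_X<\delta$. We write
\begin{equation}\label{def:u}
\cT_{\gamma(t),\sigma(t)}W(t)=Q_{\omega(t),c(t)}+\big(\ee^{\ii c(t)x/2}u(t),\,m(t),\,w(t)\big),
\end{equation}
and $U=(u_1,u_2,m,w)$. From now on, $\phi$, $N$, $\cL$, $Z_j$ and $Y_j$ are evaluated at $(\omega(t),c(t))$, except in \S\ref{S:transformed} and \S\ref{S:absence}. The four parameters are determined by the conditions
\begin{equation}\label{eq:ortho}
\langle U,Y_j\rangle=0,\quad j=1,\dots,4.
\end{equation}
At a solitary wave, the derivatives of $U$ with respect to $\sigma,\gamma,\omega,c$ are $Z_1-\frac c2Z_2$, $Z_2$, $-Z_3$, $-Z_4$. By Lemma~\ref{LE:1}(iii), the implicit function theorem applies. Together with Proposition~\ref{PR:1}, it shows that for $\delta$ small enough, depending on $\varepsilon$, the decomposition exists for all $t\geq0$ and
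\begin{equation}\label{eq:small}
\|U(t)\|_X+|\omega(t)-\omega_0|+|c(t)-c_0|\leq\varepsilon.
\end{equation}
The parameters are of class $\cC^1$, because $W$ is $\cC^1$ with values in $H^{-1}$ and the $Y_j$ are Schwartz functions.

Set
\begin{gather*}
a_1=\dot\sigma-c,\quad a_2=\dot\gamma-\omega-\frac c2\dot\sigma+\frac{c^2}4,\\
\Theta=(\Theta_1,\dots,\Theta_4)=a_1Z_1+a_2Z_2-\dot\omega Z_3-\dot cZ_4,\quad\Theta_u=\Theta_1+\ii\Theta_2.
\end{gather*}
Inserting~\eqref{def:u} into~\eqref{Z}, we find
\begin{equation}\label{eq:u}
\begin{cases}
\pt u=\ii\px^2u-\ii\big(\omega+a_2+\frac12\dot cx+N+m\big)u-\ii\phi m+a_1\px u+\Theta_u\\
\pt m=\dot\sigma\px m-\px w+\Theta_3\\
\pt w=\dot\sigma\px w-\px\big(m+2\phi u_1+|u|^2\big)+\Theta_4.
\end{cases}
\end{equation}
Equivalently, in $H^{-1}_{\rm loc}(\R)$,
\begin{equation}\label{eq:U}
\pt U=\cL U+\Theta+F+G,
\end{equation}
where
\[
F=\big(mu_2,-mu_1,0,-\px|u|^2\big),\quad G=a_1\px U+\big(a_2+\tfrac12\dot cx\big)(u_2,-u_1,0,0).
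\]

\begin{lemma}\label{LE:mod}
For $\varepsilon$ small and all $t\geq0$,
\begin{equation}\label{eq:mod}
|a_1|+|a_2|\leq C\|U\|_*,\quad|\dot\omega|+|\dot c|\leq C\|\rho U\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $b=(a_1,a_2,-\dot\omega,-\dot c)$. Differentiating~\eqref{eq:ortho} in time and using~\eqref{eq:U},
\[
(\Gamma b)_j=-\langle\cL U,Y_j\rangle-\langle F,Y_j\rangle+O\big(|b|\,\|U\|_*\big).
\]
After integration by parts, $|\langle\cL U,Y_j\rangle|\leq C\|U\|_*$ and $|\langle F,Y_j\rangle|\leq C\|\rho u\|\,\|\rho U\|$. Since $\Gamma$ is invertible and $\|\rho U\|\leq\varepsilon$, we get $|b|\leq C\|U\|_*$. For $j=3,4$, the term $\langle\cL U,Y_j\rangle$ vanishes by Lemma~\ref{LE:1}(ii), so the right-hand side is $O(\|\rho U\|^2)$. The block structure of $\Gamma$ gives the second estimate.
\end{proof}

\subsection{Outline of the proof of Theorem~\ref{TH:1}}
We compare the time integrals of $\|U\|_A^2$ and $\|U\|_*^2$ in both directions.

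The virial estimate of Proposition~\ref{PR:2} bounds the first integral by the second, up to a constant term of size $A\varepsilon^2$. It is essential that the factor in front of the second integral does not depend on $A$.

In \S\ref{S:transformed} and \S\ref{S:absence}, which are independent of the nonlinear problem, we prove Theorem~\ref{TH:2} by means of Lemma~\ref{LE:conj}.

The space $\dot X$ in Theorem~\ref{TH:2} is the one selected by the norms $\|\cdot\|_A$ as $A\to\infty$. This allows us to show in Proposition~\ref{PR:4} that, for a suitable $A$, the second integral is bounded by an arbitrarily small multiple of the first, again up to a constant term. Both integrals are then finite, and we conclude in \S\ref{S:end}.

\subsection{Virial estimate}

\begin{proposition}\label{PR:2}
There exist $C>0$ and $\varepsilon_0>0$ such that, if $A\geq A_0$ and $A\varepsilon\leq\varepsilon_0$, then for all $T\geq0$,
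\[
\int_0^T\|U\|_A^2\ud t\leq CA\varepsilon^2+C\int_0^T\|U\|_*^2\ud t.
\]
\end{proposition}

\begin{proof}
By continuity of the flow and of the decomposition~\eqref{def:u}, we may assume that $W(0)\in H^\infty$. Let
\[
\cI=\int\Phi_A\big(\Im(\bar u\px u)+mw\big).
\]
The unbounded coefficient $\frac12\dot cx$ in~\eqref{eq:u} is harmless: it contributes only $-\frac12\dot c|u|^2$ to $\pt\Im(\bar u\px u)$. The density in $\cI$ is thus $\cC^1$ in time with values in $L^1$.

We compute the contribution of each term of~\eqref{eq:u} to $\dot\cI$. A term $h$ in the equation of $u$ contributes $-\Im\int(2\Phi_A\px\bar u+\zeta_A^2\bar u)h$. For $h=\ii\px^2u$, this is
\[
2\int\zeta_A^2|\px u|^2+\int\zeta_A\zeta_A'\,\px|u|^2=2\|\px(\zeta_Au)\|^2-\frac2A|u(t,0)|^2,
\]
where we used $\zeta_A\zeta_A'=-A^{-1}\sgn(x)\zeta_A^2$. For $h=-\ii pu$ with $p$ real, the contribution is $-\int\Phi_A(\px p)|u|^2$. For $h=-\ii\phi m$, it is $\int(2\Phi_A\px u_1+\zeta_A^2u_1)\phi m$. The last two equations of~\eqref{eq:u} contribute
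\[
\int\zeta_A^2\Big(\frac{m^2+w^2}2-\dot\sigma mw\Big)-\int\Phi_Am\,\px\big(2\phi u_1+|u|^2\big)+\int\Phi_A(w\Theta_3+m\Theta_4).
\]
In the sum, the terms $\Phi_A\phi m\,\px u_1$ cancel, and the two cubic terms combine into $\int\zeta_A^2m|u|^2$. We obtain
\[
\dot\cI=2\|\px(\zeta_Au)\|^2+\int\zeta_A^2\Big(\frac{m^2+w^2}2-\dot\sigma mw\Big)+I_1+I_2+I_3,
\]
with
\begin{align*}
I_1&=-\frac2A|u(t,0)|^2-\int\Phi_AN'|u|^2+\int(\zeta_A^2\phi-2\Phi_A\phi')mu_1,\\
I_2&=\Im\int\bar u\,(2\Phi_A\px\Theta_u+\zeta_A^2\Theta_u)+\int\Phi_A(w\Theta_3+m\Theta_4),\\
I_3&=\int\zeta_A^2m|u|^2-a_1\int\zeta_A^2\Im(\bar u\px u)-\frac{\dot c}2\int\Phi_A|u|^2.
\end{align*}

Let $\beta=\frac14(1-|c_0|)>0$. By~\eqref{eq:small} and~\eqref{eq:mod}, $|\dot\sigma|\leq\frac12(1+|c_0|)$ for $\varepsilon$ small. Hence the first two terms of $\dot\cI$ add up to at least $\beta(\|U\|_A^2-\|U\|_*^2)$.

\emph{Estimate of $I_1$ and $I_2$.}
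We use $|\Phi_A|\leq|x|$, $\zeta_A\leq1$ and $|u(t,0)|^2\leq C\|\rho u\|\,\|\px(\rho u)\|$. By~\eqref{eq:mod}, we also have $|\Theta|+|\px\Theta|\leq C\rho^4\|U\|_*$. With~\eqref{eq:n1}, this gives
\[
|I_1|+|I_2|\leq C\|U\|_*\|U\|_A.
\]

\emph{Estimate of $I_3$.}
By~\eqref{eq:n3}, the first term is bounded by $CA\varepsilon\|U\|_A^2$. Since $\zeta_A^2\Im(\bar u\px u)=\Im(\zeta_A\bar u\,\px(\zeta_Au))$, the second one is at most
\[
|a_1|\,\|u\|\,\|\px(\zeta_Au)\|\leq C\varepsilon\|U\|_A^2.
\]
By $|\Phi_A|\leq A/2$ and the quadratic bound on $\dot c$ in~\eqref{eq:mod}, the third one is at most $CA\varepsilon^2\|U\|_A^2$.

For $A\varepsilon$ small enough, it follows that $\dot\cI\geq\frac\beta2\|U\|_A^2-C\|U\|_*^2$. We integrate on $[0,T]$ and use $|\cI|\leq CA\varepsilon^2$.
\end{proof}

\subsection{Transformed problem}\label{S:transformed}
In this subsection and the next one, $\omega>0$, $c\in(-1,1)$ and $\lambda\in\R\setminus\{0\}$ are fixed, and $V\in\dot X$ solves $\cL V=\ii\lambda V$. We rescale and split the acoustic field along its two characteristics by setting
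\begin{gather*}
f_1(\sqrt\omega x)=V_1(x),\quad f_2(\sqrt\omega x)=V_2(x),\\
r_1(\sqrt\omega x)=-\frac{1-c}{2\phi(0)}(V_3+V_4)(x),\quad
r_2(\sqrt\omega x)=-\frac{1+c}{2\phi(0)}(V_3-V_4)(x).
\end{gather*}
Define also
\begin{gather*}
\mu=\frac\lambda\omega,\quad k_1=-\frac\lambda{(1-c)\sqrt\omega},\quad k_2=\frac\lambda{(1+c)\sqrt\omega},\\
\theta_1=\frac{1+c}2,\quad\theta_2=\frac{1-c}2.
\end{gather*}
In the rescaled variable, $L$ becomes $\omega S^*S$ and $\phi V_3$ becomes $-4\omega q(\theta_1r_1+\theta_2r_2)$. Taking the sum and the difference of its last two components, the equation $\cL V=\ii\lambda V$ becomes
\begin{align}
S^*Sf_2&=\ii\mu f_1,\label{eq:f2}\\
S^*Sf_1&=-\ii\mu f_2+4q(\theta_1r_1+\theta_2r_2),\label{eq:f1}\\
(\px-\ii k_j)r_j&=(qf_1)',\quad j=1,2.\label{eq:r}
\end{align}
We will use only the following properties of the constants: $\mu,k_1,k_2$ are real and nonzero, $k_1\neq k_2$, $\theta_1,\theta_2>0$ and $\theta_1+\theta_2=1$.

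Let
\[
\cH=H^\infty\ \mbox{ if }\mu^2\neq1,\qquad\cH=\{f\in L^\infty:\ f'\in H^\infty\}\ \mbox{ if }\mu^2=1.
\]
In both cases, $\cH$ is stable under $\px$ and under multiplication by $\tanh x$, and $q\cH\subset H^\infty$.

\begin{lemma}\label{LE:reg}
One has $f_1,f_2\in\cH$ and $r_1,r_2\in H^\infty$.
\end{lemma}

\begin{proof}
Since $V\in\dot X$, we have $qf_j\in H^1$, and then $r_j\in H^1$ by~\eqref{eq:r}. The functions $f_\pm=f_1\pm\ii f_2$ satisfy
\[
-f_\pm''+(1\pm\mu)f_\pm=2q^2f_\pm+4q(\theta_1r_1+\theta_2r_2),
\]
where the right-hand side belongs to $H^1$ and is $O(\ee^{-|x|})$. Recall that $f_\pm'\in L^2$. If $1\pm\mu\neq0$, the equation shows that $f_\pm\in H^{-1}$, and so $f_\pm\in H^1$. If $1\pm\mu=0$, integrating from infinity gives $f_\pm'=O(\ee^{-|x|})$, and so $f_\pm$ is bounded. Higher regularity follows by differentiating this equation and~\eqref{eq:r}.
\end{proof}

From now on, we write $R_1$ and $R_2$ for $R_{k_1}$ and $R_{k_2}$, and we set
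\[
P=M^2-\mu^2.
\]

\begin{proposition}\label{PR:3}
There exist $y_1,y_2\in\cH$ such that
\begin{equation}\label{eq:y}
R_1y_1=R_2y_2\quad\mbox{and}\quad\theta_1R_1Py_1+\theta_2R_2Py_2=0.
\end{equation}
Moreover, if $y_1=y_2=0$, then $V=0$.
\end{proposition}

\begin{proof}
Let $z=Sf_2\in\cH$. By~\eqref{eq:f2} and~\eqref{eq:Sq},
\begin{equation}\label{eq:z}
\ii\mu f_1=S^*z,\quad\ii\mu\,qf_1=-(qz)'.
\end{equation}
Thus~\eqref{eq:r} reads $(\px-\ii k_j)(\ii\mu r_j)=-(qz)''$. Define
\[
g_j=-k_j^{-2}\big(\ii\mu r_j+(\px+\ii k_j)(qz)\big)\in H^\infty,\quad y_j=g_j/q.
\]
Then
\begin{equation}\label{eq:g}
(\px-\ii k_j)g_j=-qz,\quad g_j''=-k_j^2g_j-(\px+\ii k_j)(qz)=\ii\mu r_j.
\end{equation}
By~\eqref{eq:Sq}, the first relation means that $R_jy_j=z$ for $j=1,2$.

Next, we check that $y_j\in\cH$. Suppose that $R_jy=h$, where $h\in L^2$ or $h\in L^\infty$, and that $qy\to0$ at $\pm\infty$. Then, by~\eqref{eq:Sq},
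\[
y(x)=\int_x^{\pm\infty}\ee^{\ii k_j(x-x')}\frac{q(x')}{q(x)}h(x')\ud x'\quad\mbox{for }\pm x\geq0,
\]
and therefore
\begin{equation}\label{eq:conv}
|y|\leq2\,\ee^{-|\cdot|}*|h|.
\end{equation}
Applied to $y_j$, this shows that $y_j\in L^\infty$, and that $y_j\in L^2$ if $\mu^2\neq1$. The function $y_j'=(\tanh x+\ii k_j)y_j-z$ is then bounded, and $R_jy_j'=z'-q^2y_j\in L^2$. Using~\eqref{eq:conv} again, $y_j'\in L^2$. Further differentiation gives $y_j'\in H^\infty$.

Now we multiply~\eqref{eq:f1} by $\ii\mu$ and apply $S$. By~\eqref{eq:z}, \eqref{eq:g}, \eqref{eq:Sq} and $SS^*=M$,
\[
M^2z=\mu^2z+4\sum_{j=1,2}\theta_j\,q\,(qy_j)'''.
\]
By Lemma~\ref{LE:conj}, $4q(qy_j)'''=M^2z-R_jM^2y_j$. Since $\theta_1+\theta_2=1$, the terms $M^2z$ cancel. What remains is $\sum_j\theta_jR_jM^2y_j=\mu^2z=\mu^2\sum_j\theta_jR_jy_j$, which proves~\eqref{eq:y}.

Finally, assume that $y_1=y_2=0$. Then $z=0$, so that $f_1=0$ by~\eqref{eq:z}, $r_j=0$ by~\eqref{eq:g}, and $f_2=0$ by~\eqref{eq:f1}.
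\end{proof}

\subsection{Absence of internal mode and resonance}\label{S:absence}
In view of Proposition~\ref{PR:3}, Theorem~\ref{TH:2} is a consequence of the next two lemmas. In both, $y_1,y_2\in\cH$ solve~\eqref{eq:y}.

\begin{lemma}\label{LE:below}
If $\mu^2\leq1$, then $y_1=y_2=0$.
\end{lemma}

\begin{proof}
We multiply the second equation of~\eqref{eq:y} by the complex conjugate of $R_1y_1=R_2y_2$ and integrate.

If $\mu^2<1$, then $y_j\in H^\infty$. By~\eqref{eq:conj} and the Plancherel theorem,
\begin{align*}
0&=\sum_{j=1,2}\theta_j\langle Py_j,R_j^*R_jy_j\rangle\\
&=\sum_{j=1,2}\theta_j\int\big((1+\xi^2)^2-\mu^2\big)\big(1+(\xi-k_j)^2\big)|\hat y_j(\xi)|^2\ud\xi.
\end{align*}
Hence $y_1=y_2=0$.

If $\mu^2=1$, then $P=-\px(2-\px^2)\px$. We integrate on $[-B,B]$, and integrate by parts twice, to move first $R_j$ and then one derivative. Each boundary term is the product of a bounded function and a function in $H^\infty$, so it tends to $0$ as $B\to\infty$. We obtain
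\[
0=\sum_{j=1,2}\theta_j\int(2+\xi^2)\big(1+(\xi-k_j)^2\big)\big|\widehat{y_j'}(\xi)\big|^2\ud\xi,
\]
and so $y_1$ and $y_2$ are constants. The first equation of~\eqref{eq:y} becomes
\[
(\tanh x+\ii k_1)y_1=(\tanh x+\ii k_2)y_2\quad\mbox{on }\R.
\]
Thus $y_1=y_2$ and $k_1y_1=k_2y_2$. Since $k_1\neq k_2$, both constants vanish.
\end{proof}

\begin{remark}
If $k_1=k_2$, any common constant $y_1=y_2$ solves~\eqref{eq:y} at the threshold. For $k_1=k_2=0$, this is the resonance of the cubic Schr\"odinger equation. A single nonzero wave number corresponds to sound traveling in one direction only, as in the integrable model of Yajima and Oikawa~\cite{YO}.
\end{remark}

\begin{lemma}\label{LE:above}
If $\mu^2>1$, then $y_1=y_2=0$.
\end{lemma}

\begin{proof}
Let $y=(y_1-y_2)/(\ii(k_2-k_1))\in H^\infty$. From $R_2-R_1=\ii(k_2-k_1)$ and $R_1y_1=R_2y_2$, we get $y_1=R_2y$ and $y_2=R_1y$. It therefore suffices to prove that $y=0$. By~\eqref{eq:y},
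\[
\cD y=0\quad\mbox{where}\quad\cD=\theta_1R_1PR_2+\theta_2R_2PR_1.
\]
The operator $\cD$ has order six and leading coefficient $1$, and its coefficients are polynomials in $\tanh x$. Set $\nu=\sqrt{|\mu|+1}$ and $\xi_0=\sqrt{|\mu|-1}>0$.

\emph{Behavior at infinity.}
As $x\to+\infty$, the coefficients of $\cD$ converge exponentially to those of $P(\px-1-\ii k_1)(\px-1-\ii k_2)$. The characteristic roots of this operator are
\[
\pm\nu,\quad\pm\ii\xi_0,\quad1+\ii k_1,\quad1+\ii k_2.
\]
They are distinct, and only $-\nu$ has negative real part. By Levinson's theorem~\cite[Chapter~3, Theorem~8.1]{CoLe}, the solutions which tend to $0$ at $+\infty$ with their first five derivatives form a space of dimension one.

In the variable $\ee^{-2x}$, the equation has a regular singular point at the origin and no other singularity in the open unit disc. None of the numbers $-\nu-2l$, for $l=1,2,\dots$, is a characteristic root. The Frobenius method~\cite[Chapter~4]{CoLe} thus provides a nonzero solution equal to $\ee^{-\nu x}$ times a power series in $\ee^{-2x}$ converging in the unit disc. This solution spans the above space.

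The same argument applies at $-\infty$, where the roots $1+\ii k_j$ are replaced by $-1+\ii k_j$ and only $\nu$ has positive real part. Hence there are holomorphic functions $h_\pm$ on the unit disc such that
\begin{equation}\label{eq:frob}
y(x)=\ee^{\mp\nu x}h_\pm(\ee^{\mp2x})\quad\mbox{for }\pm x>0.
\end{equation}

\emph{Analytic continuation.}
The coefficients of $\cD$ are holomorphic in the strip $|\Im x|<\frac\pi2$, so $y$ extends holomorphically to this strip. By~\eqref{eq:frob}, it also extends to the half planes $\pm\Re x>0$. The extensions agree on the overlaps. Thus $y$ is a holomorphic solution of $\cD y=0$ on $\C\setminus\{\ii b:b\in\R,\ |b|\geq\frac\pi2\}$, and
\begin{equation}\label{eq:per}
y(x)=\ee^{\mp\ii\pi\nu}y(x-\ii\pi)\quad\mbox{for }\pm\Re x>0.
\end{equation}

Let $s=x-\frac{\ii\pi}2$, with $0<|s|<1$. The function $y(x-\ii\pi)$ is holomorphic in the half disc $\Im s>0$, which contains the cut. By~\eqref{eq:per}, the continuation of $y$ across the cut, from right to left, is $\ee^{-\ii\pi\nu}y(x-\ii\pi)$. On the left of the cut, this equals $\ee^{-2\ii\pi\nu}y(x)$, again by~\eqref{eq:per}. So one counterclockwise turn around $s=0$ multiplies $y$ by $\ee^{-2\ii\pi\nu}$. In other words, $s^\nu y$ is single-valued on the punctured disc.

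\emph{Behavior at the pole.}
Near $s=0$, the function $\tanh x-s^{-1}$ is holomorphic. Hence the coefficient of $\px^{6-l}$ in $\cD$ has a pole of order at most $l$. By the Fuchs criterion~\cite[Chapter~4]{CoLe}, $s=0$ is a regular singular point, so solutions grow at most like a negative power of $|s|$ in sectors. Thus $s^\nu y$ is meromorphic at $s=0$.

Assume that $y\neq0$. Then $y=s^\alpha h(s)$, with $h$ holomorphic, $h(0)\neq0$ and $\alpha+\nu\in\Z$. To leading order, $R_j$ acts as $-\partial_s+s^{-1}$ and $P$ acts as $\partial_s^4$. The coefficient of $s^{\alpha-6}$ in $\cD y$ is therefore
\[
(\alpha-1)^2(\alpha-2)(\alpha-3)(\alpha-4)(\alpha-6)\,h(0),
\]
and it must vanish. So $\alpha$ is a positive integer. It follows that $\nu\in\Z$ and that $y$ is holomorphic near $\frac{\ii\pi}2$.

Now~\eqref{eq:per} reads $y(x)=(-1)^\nu y(x-\ii\pi)$ on both half planes. As $y$ extends holomorphically across the segment $\{\ii b:-\frac\pi2<b\leq\frac\pi2\}$, it extends to an entire function of period $2\ii\pi$. By~\eqref{eq:frob}, it tends to $0$ as $|\Re x|\to\infty$, uniformly in $\Im x$. Liouville's theorem gives $y=0$, a contradiction.
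\end{proof}

\subsection{Coercivity property}
We return to the solution $U$ of~\eqref{eq:U}.

\begin{proposition}\label{PR:4}
There is $C>0$ with the following property. For every $\eta>0$, there exist $A\geq A_0$ and $K>0$ such that, for $\varepsilon$ small and all $T\geq0$,
\[
\int_0^T\|U\|_*^2\ud t\leq K\varepsilon^2+(C\eta^2+K\varepsilon^2)\int_0^T\|U\|_A^2\ud t.
\]
\end{proposition}

We first prove a stationary version of this estimate, uniformly in the time frequency. Below, $H^{-1}_A$ denotes the dual of $H^1_0((-A,A),\C^4)$.

\begin{lemma}\label{LE:stat}
For every $\eta>0$, there exists $A\geq A_0$ such that, for all $\lambda\in\R$, $V\in X_\C$ and $b=(b_1,b_2)\in\C^2$,
\begin{multline*}
\|V\|_*\leq\eta\big(\|V\|_A+|b|\big)+A\sum_{j=1}^4|\langle V,Y_j^0\rangle|\\
+A\,\big\|(\ii\lambda-\cL^0)V-b_1Z_1^0-b_2Z_2^0\big\|_{H^{-1}_A}.
\end{multline*}
\end{lemma}

\begin{proof}
Suppose that the statement fails for some $\eta>0$. For every integer $A\geq A_0$, there are then $\lambda^A$, $V^A$ and $b^A$ such that $\|V^A\|_*=1$, $\|V^A\|_A+|b^A|\leq\eta^{-1}$ and
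\begin{equation}\label{eq:seq}
\sum_{j=1}^4|\langle V^A,Y_j^0\rangle|+\big\|(\ii\lambda^A-\cL^0)V^A-b_1^AZ_1^0-b_2^AZ_2^0\big\|_{H^{-1}_A}\leq\frac1A.
\end{equation}
On any bounded interval, $\zeta_A\to1$ in $W^{1,\infty}$ as $A\to\infty$. Along a subsequence, we may therefore assume that $b^A\to b$, that $\lambda^A\to\lambda\in[-\infty,+\infty]$, and that both $V^A$ and $\zeta_AV^A$ converge to some $V$ weakly in $H^1\times H^1\times L^2\times L^2$ on every bounded interval.

By weak lower semicontinuity, the bound on $\|V^A\|_A$ implies that $V\in\dot X$. By Rellich's theorem and the uniform tail estimate~\eqref{eq:n2}, $\|V^A-V\|_*\to0$. In particular,
\[
\|V\|_*=1\quad\mbox{and}\quad\langle V,Y_j^0\rangle=0\ \mbox{ for }j=1,\dots,4.
\]

If $\lambda$ is infinite, then~\eqref{eq:seq} shows that $\lambda^A\langle V^A,h\rangle$ is bounded for every test function $h$. Thus $V=0$, which is absurd. So $\lambda\in\R$, and passing to the limit,
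\[
(\ii\lambda-\cL^0)V=b_1Z_1^0+b_2Z_2^0.
\]
If $\lambda\neq0$, then by Lemma~\ref{LE:1}(i), the function $V-(\ii\lambda)^{-1}(b_1Z_1^0+b_2Z_2^0)$ satisfies the assumptions of Theorem~\ref{TH:2}, and so it vanishes. If $\lambda=0$, then $V-b_1Z_4^0-b_2Z_3^0$ is annihilated by $\cL^0$, and Lemma~\ref{LE:1}(iv) applies. In both cases, $V\in\Span(Z_1^0,\dots,Z_4^0)$. The orthogonality relations and Lemma~\ref{LE:1}(iii) then give $V=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PR:4}]
Let $A$ be given by Lemma~\ref{LE:stat}. We freeze the parameters in~\eqref{eq:U} and write
\[
\pt U=\cL^0U+a_1Z_1^0+a_2Z_2^0+E,
\]
where
\[
E=(\cL-\cL^0)U+\sum_{j=1,2}a_j(Z_j-Z_j^0)-\dot\omega Z_3-\dot cZ_4+F+G.
\]
By~\eqref{eq:n1}, $\|U\|_{L^2(-A,A)}\leq K\|U\|_A$. The coefficients of $\cL-\cL^0$ are $O(\varepsilon)$, and $\|u\|_{L^\infty}\leq C\varepsilon$. Hence
\[
\|(\cL-\cL^0)U\|_{H^{-1}_A}+\|F\|_{H^{-1}_A}\leq C\varepsilon\|U\|_{L^2(-A,A)}.
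\]
The other terms of $E$ are estimated by~\eqref{eq:small} and~\eqref{eq:mod}. Moreover, $\langle U,Y_j^0\rangle=\langle U,Y_j^0-Y_j\rangle$ by~\eqref{eq:ortho}. Altogether,
\begin{equation}\label{eq:E}
\|E\|_{H^{-1}_A}+\sum_{j=1}^4|\langle U,Y_j^0\rangle|\leq K\varepsilon\|U\|_A,\quad|a_1|+|a_2|\leq C\|U\|_A.
\end{equation}

Since $\|U\|_*\leq\varepsilon$, we may assume that $T\geq3$. Choose $\chi\in\cC_c^1((0,T))$ with $0\leq\chi\leq1$, $|\chi'|\leq2$ and $\chi=1$ on $[1,T-1]$. Denote by $V(\lambda)$ and $b_j(\lambda)$ the Fourier transforms in time of $\chi U$ and $\chi a_j$. Then $V(\lambda)\in X_\C$, and
\[
(\ii\lambda-\cL^0)V(\lambda)-b_1(\lambda)Z_1^0-b_2(\lambda)Z_2^0
\]
is the Fourier transform of $\chi'U+\chi E$, as a function with values in $H^{-1}_A$. We apply Lemma~\ref{LE:stat} for each $\lambda$, take squares and integrate in $\lambda$. All the norms involved are Hilbert norms, so the Plancherel theorem and~\eqref{eq:E} give
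\[
\int\|\chi U\|_*^2\ud t\leq(C\eta^2+K\varepsilon^2)\int_0^T\|U\|_A^2\ud t+K\int|\chi'|^2\|U\|^2\ud t.
\]
The last term is at most $K\varepsilon^2$, and $\int_0^T(1-\chi^2)\|U\|_*^2\ud t\leq2\varepsilon^2$. This proves the proposition.
\end{proof}

\subsection{End of the proof of Theorem~\ref{TH:1}}\label{S:end}
Let $\eta>0$, and let $A$ be given by Proposition~\ref{PR:4}. If $\varepsilon$ is small and $A\varepsilon\leq\varepsilon_0$, Propositions~\ref{PR:2} and~\ref{PR:4} yield, for all $T\geq0$,
\[
\int_0^T\|U\|_A^2\ud t\leq K\varepsilon^2+(C\eta^2+K\varepsilon^2)\int_0^T\|U\|_A^2\ud t,
\]
where $C$ does not depend on $\eta$ or $A$. We first fix $\eta$ such that $C\eta^2\leq\frac14$. This determines $A$ and $K$ in terms of $(\omega_0,c_0)$. We then take $\varepsilon$ small enough that also $K\varepsilon^2\leq\frac14$, and choose $\delta$ so that~\eqref{eq:small} holds. The integrals are finite, so the last term can be absorbed. Letting $T\to\infty$ and using~\eqref{eq:n1},
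\begin{equation}\label{eq:final}
\int_0^\infty\big(\|\rho\,\px u\|^2+\|\rho U\|^2\big)\ud t\leq C\int_0^\infty\|U\|_A^2\ud t\leq K\varepsilon^2.
\end{equation}

For smooth solutions, \eqref{eq:u} gives
\begin{align*}
\frac{\textnormal{d}}{\textnormal{d}t}\|\rho U\|^2
&=\int(\rho^2)'\Big(2\Im(\bar u\px u)-a_1|u|^2+2mw-\dot\sigma(m^2+w^2)\Big)\\
&\quad+2\int\rho^2\Big(U\cdot\Theta-\phi mu_2-w\,\px\big(2\phi u_1+|u|^2\big)\Big).
\end{align*}
By~\eqref{eq:small} and~\eqref{eq:mod}, the right-hand side is $O(\|\rho\,\px u\|^2+\|\rho U\|^2)$. By density, any solution under consideration satisfies, for $0\leq t_1\leq t_2$,
\[
\Big|\|\rho U(t_2)\|^2-\|\rho U(t_1)\|^2\Big|\leq C\int_{t_1}^{t_2}\big(\|\rho\,\px u\|^2+\|\rho U\|^2\big)\ud t.
\]
In view of~\eqref{eq:final}, $\|\rho U(t)\|^2$ has a limit as $t\to+\infty$, and this limit is zero because the function is integrable. Since $\|\rho u\|_{L^\infty}^2\leq C\|\rho u\|\,\|u\|_{H^1}$, we have proved that
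\begin{equation}\label{eq:lim}
\lim_{t\to+\infty}\big(\|\rho u(t)\|_{L^\infty}+\|\rho U(t)\|\big)=0.
\end{equation}

By~\eqref{eq:mod} and~\eqref{eq:final}, $\dot\omega$ and $\dot c$ are integrable on $[0,\infty)$. Thus $(\omega(t),c(t))$ converges to some $(\omega_+,c_+)$, which is $\varepsilon$-close to $(\omega_0,c_0)$ by~\eqref{eq:small}, and $Q_{\omega(t),c(t)}\to Q_{\omega_+,c_+}$ in $X$. Together with~\eqref{def:u} and~\eqref{eq:lim}, this gives the strong local convergence in~\eqref{eq:AS}. Weak convergence in $X$ follows, since the solution is bounded in $X$.

Finally, $a_1(t)$ and $a_2(t)$ tend to $0$ by~\eqref{eq:mod} and~\eqref{eq:lim}. By their definitions, $\dot\sigma\to c_+$ and $\dot\gamma\to\omega_++\frac14c_+^2$. The proof of Theorem~\ref{TH:1} is complete.

\end{document}
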